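\documentclass[10pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\R{{\mathbb R}}
\def\H{{\mathcal H}}
\def\e{\varepsilon}
\def\Om{\Omega}
\def\p{\partial}
\def\na{\nabla}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[A Bernoulli problem with small surface tension]{A two-phase Bernoulli problem\\ with arbitrarily small surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the minimizers of
$$J_\sigma[u,E]=\int_\Om|\na u|^2+|E\cap\Om|+\sigma\Per(E,\Om),\qquad u\ge0\text{ in }E,\quad u\le0\text{ outside }E.$$
This energy joins the functional of Alt, Caffarelli and Friedman to that of Athanasopoulos, Caffarelli, Kenig and Salsa. The limit $\sigma\to0$ is singular, since $\sigma$ multiplies the term of highest order in the free boundary condition.

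We develop a regularity theory whose constants do not depend on $\sigma\in(0,\infty)$. Minimizers are uniformly Lipschitz continuous, and flat free boundaries are uniformly smooth. If $n\le6$, the curvature of the free boundary and all its derivatives are bounded independently of $\sigma$.

If $n\ge7$, the same estimates hold at scale $r$ outside a set whose $r$-neighborhood has volume at most $Cr^q$, for any $q<7$. Neither the dimension $6$ nor the exponent $7$ can be raised.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

There are two classical ways of penalizing the interface of a function that is harmonic in each of two phases. In~\cite{AC,ACF} one adds to the Dirichlet energy the {\em volume} of a phase, and in~\cite{ACKS} its {\em perimeter}. Dipierro, Karakhanyan and Valdinoci~\cite{DKV} connected the two by means of a nonlinear function of the volume, and found that the blow-up limits of their problem belong to the first theory. Here we keep both terms, and ask for estimates that are valid however the two are weighted.

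In the plane, the question concerns two ideal fluids with stream function $u$. Along the interface, the laws of Bernoulli and of Young and Laplace give
\begin{equation}\label{BYL}
|\na u^+|^2-|\na u^-|^2=1+\sigma H,
\end{equation}
where $H$ is the mean curvature and $\sigma$ is the surface tension. The usual Bernoulli condition is obtained by dropping $\sigma H$ when $\sigma$ is small. To justify this pointwise, one needs a bound on $H$ that survives as $\sigma\to0$.

Neither classical theory provides such a bound. The interface is an almost minimal surface only at scales below $\sigma$, so that, even in the plane, this approach bounds the curvature by $C/\sigma$, which says nothing about $\sigma H$. On the other hand, at scales below $\sigma$ the problem is not a perturbation of the Bernoulli problem. The two theories do not even have the same critical dimension: singularities first occur in $\R^8$ for minimal surfaces, and in $\R^7$ for the Bernoulli problem.

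We prove that the uniform bound holds exactly when $n\le6$, and we find its substitute in higher dimension.

\subsection{Problem set-up}
Let $\Om\subset\R^n$ be open, $n\ge2$. A pair $(u,E)$ is {\em admissible} if $u\in W^{1,2}_{\rm loc}(\Om)$, the set $E$ has locally finite perimeter in $\Om$, $u\ge0$ a.e.\ in $E$ and $u\le0$ a.e.\ in $\Om\setminus E$. Given $\lambda\in\R$ and $\sigma>0$, we call it a {\em minimizer} in $\Om$ if, for every open $D\Subset\Om$, the energy
\begin{equation}\label{EN}
\int_D|\na u|^2+\lambda|E\cap D|+\sigma\Per(E,D)
\end{equation}
is least among the admissible pairs that agree with $(u,E)$ outside a compact subset of $D$.

The pair $(-u,\Om\setminus E)$ is then a minimizer with $-\lambda$ in place of $\lambda$. Using this and multiplying $u$ by a constant, any $\lambda\ne0$ reduces to $\lambda=1$. {\em We take $\lambda=1$ throughout}, except in Sections~\ref{sec:basic}--\ref{sec:lip}, where we allow $\lambda=\pm1$ in order to use the symmetry. If $(u,E)$ is a minimizer with tension $\sigma$, then
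\begin{equation}\label{SCALE}
\Big(\frac{u(x_0+r\,\cdot)}r,\ \frac{E-x_0}r\Big)\quad\text{is a minimizer with tension }\frac\sigma r.
\end{equation}

Let $\Om^+$ be the set of points having a neighborhood contained in $E$ up to a null set, and let $\Om^-$ be the analogous set for $\Om\setminus E$. The {\em free boundary} is $\Gamma:=\Om\setminus(\Om^+\cup\Om^-)$.

For $k\ge2$ and $x\in\Gamma$, the {\em regularity radius} $\rho_k(x)$ is the supremum of the $r>0$ such that $B_r(x)\subset\Om$ and, after a rigid motion that sends $x$ to $0$,
$$\Gamma\cap B_r=\{x_n=f(x')\}\cap B_r,\qquad f\in C^k(B_r'),\qquad r^{l-1}|D^lf|\le1\quad\text{for }1\le l\le k.$$
If there is no such $r$, we set $\rho_k(x):=0$. The second fundamental form $A$ of $\Gamma$ satisfies $|\na^{l}A|\le C\rho_k^{-l-1}$ for $l\le k-2$.

\subsection{Main results}
We begin with the optimal regularity of $u$. For $\lambda=0$ and fixed $\sigma$, it is due to~\cite{ACKS}.

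\begin{thm}\label{thm:lip}
Let $(u,E)$ be a minimizer in $\Om$ with $\|u\|_{L^2(\Om)}\le M$, and let $D\Subset\Om$. Then $\|\na u\|_{L^\infty(D)}\le C$, where $C$ depends only on $n$, $M$ and $\dist(D,\p\Om)$.
\end{thm}

The next result deals with minimizers that are close to a {\em two-plane solution}
$$P_\beta(x):=\sqrt{1+\beta^2}\;x_n^+-\beta\,x_n^-,\qquad\beta\ge0.$$
The value $\beta=0$ is allowed, so the negative phase may degenerate or be absent.

\begin{thm}\label{thm:flat}
For any $k\ge2$ and $L>0$ there exists $\e_0=\e_0(n,k,L)>0$ with the following property. Let $(u,E)$ be a minimizer in $B_1$, with $\sigma\le\e_0$ and $|u-P_\beta|\le\e_0$ in $B_1$ for some $\beta\in[0,L]$. Then, in $B_{1/2}$, the free boundary is the graph of a function $f$ with $\|f\|_{C^k(B_{1/2}')}\le1$.
\end{thm}

Our main result needs no flatness, and no restriction on $\sigma$.

\begin{thm}\label{thm:main}
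Let $\sigma\in(0,\infty)$, $k\ge2$, and let $(u,E)$ be a minimizer in $B_1\subset\R^n$ with $\|u\|_{L^2(B_1)}\le M$.
\begin{itemize}
\item[(i)] If $n\le6$, then $\rho_k\ge c$ on $\Gamma\cap B_{1/2}$.
\item[(ii)] If $n=7$, then $\rho_k\ge c\min\{\sigma,1\}$ on $\Gamma\cap B_{1/2}$.
\item[(iii)] If $n\ge7$ and $q\in(0,7)$, then for every $r\in(0,1)$ the set $\{x\in\Gamma\cap B_{1/2}:\rho_k(x)\le r\}$ is covered by $Cr^{q-n}$ balls of radius $r$. In particular, its $r$-neighborhood has volume at most $Cr^q$.
\end{itemize}
The constants $c,C>0$ depend only on $n$, $k$, $M$ and $q$.
\end{thm}

Thus, for $n\le6$, the last term in~\eqref{BYL} is $O(\sigma)$ in every $C^k$ norm. Applying (i) to the blow-downs~\eqref{SCALE}, we also obtain a theorem of Bernstein type.

\begin{cor}
Let $n\le6$ and let $(u,E)$ be a minimizer in $\R^n$ with $|u(x)|\le C(1+|x|)$. Then $\Gamma$ is empty or a hyperplane.
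\end{cor}

The thresholds in Theorem~\ref{thm:main} are optimal:

\begin{thm}\label{thm:sharp}
If $n\ge7$, the conclusion of Theorem~\ref{thm:main}(i) is false, and so is that of (iii) for every $q>7$.
\end{thm}

Estimates of this kind suit the nonlinear energies of~\cite{DKV,DKV2}, in which the coefficients of the free boundary condition are selected by the minimizer. Suppose that $\Om$ is bounded and that $(u,E)$ minimizes
$$\int_\Om|\na u|^2+\Phi\big(|E\cap\Om|,\Per(E,\Om)\big),$$
with $\Phi$ concave and differentiable, and with $\Per(E,\Om)<\infty$. As observed in~\cite{DKV} for functions of the volume, concavity makes $(u,E)$ a minimizer of~\eqref{EN}, where $(\lambda,\sigma)$ is the gradient of $\Phi$ at the minimizer. If $\lambda,\sigma>0$, our theorems apply to $u/\sqrt\lambda$, and they require no bound on the self-driven tension $\sigma$.

\medskip
Let us indicate what is taken from earlier work. The number $7$ comes from the classification of one-phase minimizing cones: they are flat for $n\le4$ by~\cite{CJK,JS} and for $n=5,6$ by the recent preprint~\cite{OA}, while a singular one exists for $n=7$ by~\cite{DJ}; see also the survey~\cite{FR}. If one uses only~\cite{JS}, our proof gives (i) for $n\le4$, and (iii) for $n\ge5$ and $q<5$. Uniform estimates for other singular approximations of the Bernoulli problem are found in~\cite{AS,AF}.

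The proof of Theorem~\ref{thm:lip} combines the monotonicity formula of~\cite{ACF} with a doubling of variables in the style of~\cite{IL}. The doubling produces a test surface whose mean curvature has a favorable sign, and this removes $\sigma$ from the estimate. Theorem~\ref{thm:flat} follows the linearization scheme of De Silva~\cite{DS} and De Silva, Ferrari and Salsa~\cite{DFS}, with two changes. We compare with exact analytic solutions, which gives all derivatives at once. We also replace the Harnack inequality by a direct comparison with the solution of the linearized problem, in the spirit of the half-relaxed limits of Barles and Perthame. This treats degenerate and nondegenerate negative phases together.

We do not settle the endpoint $q=7$. Nor do we obtain new information on the singular set when $\sigma=0$, whose dimension is an input of the proof.

\subsection{Organization of the paper}
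Section~\ref{sec:basic} contains the first properties of minimizers, and Section~\ref{sec:fb} a viscosity form of~\eqref{BYL}. Theorem~\ref{thm:lip} is proved in Section~\ref{sec:lip}. Sections~\ref{sec:nondeg} and~\ref{sec:limit} deal with nondegeneracy and with the limit $\sigma\to0$. Theorems~\ref{thm:flat}, \ref{thm:main} and~\ref{thm:sharp} are proved in Sections~\ref{sec:flat}, \ref{sec:partial} and~\ref{sec:sharp}, respectively.

\section*{Notation}
\begin{itemize}
\item $x=(x',x_n)$ and $\bar x=(x',-x_n)$. Balls of $\R^{n-1}$ are denoted by $B_r'$.
\item $u^\pm=\max\{\pm u,0\}$, and likewise for $x_n$, $\varphi$ and $\psi$. On other symbols, $\pm$ labels the phase.
\item $H_\varphi=-\dv(\na\varphi/|\na\varphi|)$. On $\{\varphi=0\}$ it is the mean curvature of $\{\varphi>0\}$, positive for a ball.
\item $J_0[v]=\int|\na v|^2+\chi_{\{v>0\}}$, for functions $v$ of any sign.
\end{itemize}

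\section{Existence and basic properties of minimizers}\label{sec:basic}

Admissibility is preserved by a.e.\ convergence of $u$ and $\chi_E$. Hence minimizers with prescribed values outside a ball exist by the direct method.

\begin{lem}\label{lem:basic}
Let $(u,E)$ be a minimizer in $B_1$, with $\|u\|_{L^2(B_1)}\le M$. Then $u^+$ and $u^-$ are subharmonic. The function $u$ is continuous, harmonic in $\Om^+\cup\Om^-$ and zero on $\Gamma$. Moreover,
\begin{equation}\label{PROD}
\sup_{B_r(x)}u^+\cdot\sup_{B_r(x)}u^-\le C(n,M)\,r^2\qquad\text{for }x\in B_{3/4},\ r\le1/100.
\end{equation}
\end{lem}

\begin{proof}
For $t>0$ and $0\le\phi\in C_0^\infty(B_1)$, the pair $(\max\{u^+-t\phi,0\}-u^-,E)$ is admissible. Thus $\int|\na u^+|^2\le\int|\na(u^+-t\phi)|^2$, and $u^+$ is subharmonic. The same holds for $u^-$.

The monotonicity formula of~\cite{ACF}, in the version of~\cite{V} for $W^{1,2}$ subharmonic functions with $u^+u^-=0$ a.e., gives
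$$\int_{B_{2r}(x)}|\na u^+|^2\int_{B_{2r}(x)}|\na u^-|^2\le C(n,M)\,r^{2n}.$$
Let $m^\pm$ be the averages of $u^\pm$ on $B_{2r}(x)$. The average of $(u^+-m^+)(u^--m^-)$ is $-m^+m^-$, so $m^+m^-\le Cr^2$ by the Poincar\'e inequality. Subharmonicity now yields~\eqref{PROD}.

By~\eqref{PROD}, one of $u^\pm$, say $u^-$, is at most $Cr$ in $B_r(x)$. Then $\int_{B_{3r/4}(x)}|\na u^-|^2\le Cr^n$ by the Caccioppoli inequality. Multiply $u^-$ by a cutoff that vanishes in $B_{r/2}(x)$ and equals $1$ outside $B_{3r/4}(x)$, replace $u^+$ in $B_{r/2}(x)$ by its harmonic extension $h$, and add $B_{r/2}(x)$ to $E$. Minimality gives
$$\int_{B_{r/2}(x)}|\na(u-h)|^2\le C(1+\sigma)\,r^{n-1}.$$
The standard Morrey iteration shows that $u$ is locally $C^{0,1/2}$. Only the continuity will be used.

It follows that $u\ge0$ on $\Om^+\cup\Gamma$ and $u\le0$ on $\Om^-\cup\Gamma$. In a ball compactly contained in $\Om^+$ or in $\Om^-$, the harmonic replacement of $u$ is admissible, so $u$ is harmonic there.
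\end{proof}

\section{Free boundary condition}\label{sec:fb}

\begin{lem}\label{lem:visc}
Let $(u,E)$ be a minimizer, $y\in\Gamma$ and $a,b\ge0$. Let $\varphi$ be smooth near $y$, with $\varphi(y)=0$ and $|\na\varphi(y)|=1$.
\begin{itemize}
\item[(a)] If $\{\varphi>0\}\subset\Om^+$ and $u\ge a\varphi^+-b\varphi^-$ near $y$, then $a^2-b^2\le\lambda+\sigma H_\varphi(y)$.
\item[(b)] If $\{\varphi<0\}\subset\Om^-$ and $u\le a\varphi^+-b\varphi^-$ near $y$, then $a^2-b^2\ge\lambda+\sigma H_\varphi(y)$.
\end{itemize}
\end{lem}

\begin{proof}
By symmetry it suffices to prove (a). Suppose that $a^2-b^2>\lambda+\sigma H_\varphi(y)$. Replace $\varphi$ by $\varphi+K\varphi^2$, and $(a,b)$ by $((1-\eta)a,(1+\eta)b)$, with $K$ large and $\eta>0$ small. The hypotheses and the strict inequality persist near $y$, and now $\Delta\varphi(y)\ge1$. Set
$$\psi:=\varphi-\eta|x-y|^2+\tau.$$
If $\eta$ is small, there is a ball $B$ centered at $y$ and independent of $\tau$, in which the hypotheses hold, $\na\psi\neq0$, and
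\begin{equation}\label{STRICT}
\Delta\psi>0,\qquad(a^2-b^2)|\na\psi|^2>\lambda+\sigma H_\psi.
\end{equation}
In $B$, define
$$v:=a\psi^+-b\psi^-,\qquad W:=\{\psi>0\},\qquad G:=\{u<v\}.$$
Up to null sets, $G$ and $W\setminus E$ lie in $\{\eta|x-y|^2\le\tau\}$. Hence $(\max\{u,v\},E\cup W)$ is a competitor for small $\tau>0$. Also $|W\setminus E|>0$, since $y\in\Gamma\cap W$.

By the submodularity of the perimeter, and the divergence theorem for $-\na\psi/|\na\psi|$,
\begin{equation}\label{PER}
\Per(E\cup W,B)-\Per(E,B)\le\Per(W,B)-\Per(W\cap E,B)\le\int_{W\setminus E}H_\psi.
\end{equation}
For a set $F$, let $c_F$ be equal to $a$ on $F$ and to $b$ elsewhere. Let $T(t):=at$ for $t\ge0$ and $T(t):=bt$ for $t<0$. Then, almost everywhere,
$$|\na u|^2\ge2\na T(u)\cdot\na\psi-c_E^2|\na\psi|^2,\qquad|\na v|^2=2\na T(v)\cdot\na\psi-c_W^2|\na\psi|^2.$$
The function $T(\max\{u,v\})-T(u)$ is nonnegative and compactly supported in $B$, and $\Delta\psi>0$. Since $G\cap E\subset W$ up to a null set, we get
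\begin{equation}\label{DIR}
\int_G\big(|\na u|^2-|\na v|^2\big)\ge(a^2-b^2)\int_{(G\cap W)\setminus E}|\na\psi|^2\ge(a^2-b^2)\int_{W\setminus E}|\na\psi|^2.
\end{equation}
For the last step, note that $W\setminus E\subset G$ up to a null set if $a>0$, while $a^2-b^2\le0$ if $a=0$. By~\eqref{STRICT}, \eqref{PER} and~\eqref{DIR}, the competitor has strictly smaller energy, which is a contradiction.
\end{proof}

\section{Lipschitz continuity of the minimizers}\label{sec:lip}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
By scaling, it suffices to take $\Om=B_1$ and to bound $\na u$ in $B_{1/8}$. Subharmonicity gives $|u|\le M'$ in $B_{7/8}$, with $M'=M'(n,M)$. We claim that, for $K=K(n,M)$ large,
\begin{equation}\label{LIN}
u(x_0)\le K|x_0-z|\qquad\text{for all }x_0\in B_{1/4}\text{ and }z\in\Gamma\cap\overline{B_{3/4}}.
\end{equation}
By symmetry the same then holds for $-u$, and the theorem follows from the gradient estimate for harmonic functions.

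Let $\omega(t):=t-t^2/4$ and $w(x):=u(x)-16M'|x-x_0|^2$. If~\eqref{LIN} fails, then
$$w(x)-K\omega(|x-y|),\qquad x\in\overline{B_{1/4}(x_0)},\quad y\in\Gamma\cap\overline{B_{3/4}},$$
has a positive maximum, at a pair that we call $(x,y)$. Put $s:=|x-y|$. Then $x\in B_{1/4}(x_0)$ and $u(x)>Ks/2$. Hence $0<s\le2M'/K<1/8$. Since $\omega$ is increasing on $[0,2]$, the point $y$ is a nearest point of $\Gamma$ to $x$, and $B_s(x)\subset\Om^+$. With $e:=(x-y)/s$, maximality in the first variable gives
$$\na w(x)=K\omega'(s)\,e,\qquad w_{ee}(x)\le-K/2.$$
Define, for $z$ near $y$,
$$\varphi(z):=\frac{w(z+x-y)-w(x)}{K\omega'(s)}.$$
Comparing with the pair $(z+x-y,z)$, we see that $\varphi\le0$ on $\Gamma$ near $y$. For small $r$ the set $\{\varphi>0\}\cap B_r(y)$ is connected and meets $B_s(x)$, so it lies in $\Om^+$. Moreover $\na\varphi(y)=e$, and
\begin{equation}\label{SIGN}
H_\varphi(y)=\frac{w_{ee}(x)-\Delta w(x)}{K\omega'(s)}\le\frac{-K/2+32nM'}{K\omega'(s)}\le0
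\end{equation}
for $K$ large.

The Harnack inequality in $B_s(x)$ gives $u(y+re/2)\ge cKr$ for $r<s$, with $c=c(n)$. As $r\to0$, the sets $\{\pm\varphi>0\}\cap B_r(y)$ become half-balls after rescaling. So, for $r$ small, the Harnack inequality and the Hopf barrier give $u\ge c'K\varphi$ in $\{\varphi>0\}\cap B_{r/4}(y)$, with $c'=c'(n)$.

By~\eqref{PROD} we also have $u^-\le Cr/K$ in $B_r(y)$. Since $u^-$ is subharmonic and vanishes on $\{\varphi\ge0\}$, a barrier gives $u^-\le(C/K)\varphi^-$ in $B_{r/4}(y)$. Now Lemma~\ref{lem:visc}(a) and~\eqref{SIGN} imply that
$$(c'K)^2-(C/K)^2\le1,$$
which is false for large $K$. This proves~\eqref{LIN}.
\end{proof}

When $\sigma$ is bounded from below, the Lipschitz bound brings us within the theory of minimal surfaces. Call $E$ {\em $\Lambda$-minimal} if $\Per(E,B_r(x))\le\Per(F,B_r(x))+\Lambda r^n$ whenever $E\triangle F\Subset B_r(x)$, for the balls in the domain under consideration. We recall the following facts from~\cite{T}.
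\begin{itemize}
\item[(T1)] Sequences of $\Lambda$-minimal sets subconverge to $\Lambda$-minimal sets, and their boundaries converge locally in the Hausdorff sense.
\item[(T2)] The boundary of a $\Lambda$-minimal set is a $C^{1,1/2}$ hypersurface outside a closed set, which is empty if $n\le7$ and has dimension at most $n-8$ otherwise.
\item[(T3)] If a $\Lambda$-minimal set in $B_1$ lies between $\{x_n>\e\}$ and $\{x_n>-\e\}$, with $\e\le\e(n,\Lambda)$, then in $B_{7/8}$ its boundary is a graph in the direction $e_n$, with $C^{1,1/2}$ norm at most $C(n,\Lambda)$.
\end{itemize}

\begin{lem}\label{lem:fixed}
Let $(u,E)$ be a minimizer in $B_2$ with $|\na u|\le L$ and $\sigma\ge\sigma_*>0$. Then $E$ is $\Lambda$-minimal in $B_{3/2}$, with $\Lambda=\Lambda(n,L,\sigma_*)$. If the hypothesis of {\rm(T3)} holds, then in $B_{1/2}'\times(-\frac12,\frac12)$ the free boundary is the graph of a function with $C^m$ norm at most $C(n,L,\sigma_*,m)$, for every $m$.
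\end{lem}

\begin{proof}
Only the balls $B_r(x)\subset B_{3/2}$ that meet $\Gamma$ matter, and then $|u|\le3Lr$ in $B_{5r/4}(x)$. Multiply $u$ by a cutoff that vanishes in $B_r(x)$ and equals $1$ outside $B_{5r/4}(x)$. This costs at most $Cr^n$ and makes every change of $E$ in $B_r(x)$ admissible, which proves the first claim.

If $\Gamma$ is a $C^{1,1/2}$ graph, then $u^\pm$ are $C^{1,1/2}$ up to $\Gamma$ from their sides, and domain variations give~\eqref{BYL} in the weak sense. We conclude by applying the Schauder estimates alternately to this prescribed mean curvature equation and to $u^\pm$.
\end{proof}

\section{Nondegeneracy of minimizers}\label{sec:nondeg}

From now on $\lambda=1$. We adapt the argument of~\cite{AC}, in which the perimeter produces an additional boundary term.

\begin{lem}\label{lem:nondeg}
There exists $\delta=\delta(n)>0$ such that, if $(u,E)$ is a minimizer in $B_r(x)$, with $\sigma\le\delta r$ and $u\le\delta r$ in $B_r(x)$, then $B_{r/4}(x)\subset\Om^-$.
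\end{lem}

\begin{proof}
We may take $B_r(x)=B_1$. Let $V(\rho):=|E\cap B_\rho|$. For $\rho\in(\frac14,\frac12)$, let $v$ be zero in $\overline{B_\rho}$, harmonic in $B_1\setminus\overline{B_\rho}$ and equal to $2\delta$ on $\p B_1$. Comparing with $(\min\{u,v\},E\setminus B_\rho)$ we find, for a.e.\ $\rho$,
\begin{align*}
\int_{B_\rho}|\na u^+|^2+V(\rho)+\sigma\Per(E,B_\rho)-\sigma V'(\rho)
&\le-2\int_{\{u>v\}\setminus B_\rho}\na v\cdot\na(u-v)\\
&\le C\delta\int_{\p B_\rho}u^+\le C\delta\Big(\int_{B_\rho}|\na u^+|^2+V(\rho)\Big).
\end{align*}
The last step uses the $W^{1,1}$ trace inequality and $\{u>0\}\subset E$. For small $\delta$ it follows that $V/2+\sigma\Per(E,B_\rho)\le\sigma V'$. By the isoperimetric inequality,
$$\frac V{2\sigma}+c\,V^{1-1/n}\le2V'.$$
If $V(1/4)>0$, integration gives
$$\frac18\le\int_0^{|B_1|}\frac{dt}{t/(2\delta)+c\,t^{1-1/n}}.$$
The right hand side tends to $0$ as $\delta\to0$. Hence $V(1/4)=0$ if $\delta$ is small.
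\end{proof}

\section{Limits of vanishing surface tension}\label{sec:limit}

\begin{prop}\label{prop:limit}
Let $(u_j,E_j)$ be minimizers in $\Om$ with tensions $\sigma_j\to0$, and suppose that $u_j\to u$ locally uniformly. Then $u$ minimizes $J_0$ in every ball $B\Subset\Om$. Moreover, any compact subset of $\{u>0\}$ lies in $\Om_j^+$ for large $j$, and any compact subset of the interior of $\{u\le0\}$ lies in $\Om_j^-$ for large $j$.
\end{prop}

\begin{proof}
The last sentence follows from the uniform convergence and Lemma~\ref{lem:nondeg}. That lemma also gives $\sup_{B_r(x)}u\ge\delta r$ for $x\in\p\{u>0\}$ and small $r$. Since $u$ is locally Lipschitz by Theorem~\ref{thm:lip}, the set $\p\{u>0\}$ has no points of density, so it is null. Therefore $\chi_{E_j}\to\chi_{\{u>0\}}$ in $L^1_{\rm loc}$.

The functions $u_j$ and $u$ are harmonic where they do not vanish. Thus $\int\phi|\na u_j|^2=-\int u_j\na u_j\cdot\na\phi$ for $\phi\in C_0^\infty(\Om)$, and likewise for $u$. It follows that $u_j\to u$ in $W^{1,2}_{\rm loc}$.

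Let $w$ be smooth near $\overline B$, with $0$ as a regular value. If $w<u$ on $\p B$, then for large $j$ the pair $(\max\{u_j,w\},E_j\cup\{w>0\})$ is a competitor in $B$. Its perimeter exceeds that of $E_j$ by at most $\Per(\{w>0\},B)$. Since $\sigma_j\to0$, we obtain $J_0[u]\le J_0[\max\{u,w\}]$ in $B$. In the same way, $J_0[u]\le J_0[\min\{u,w\}]$ if $w>u$ on $\p B$.

Now let $v-u\in W^{1,2}(B)$ have compact support $K\subset B$. Apply these inequalities to $w=v_\epsilon+\tau\zeta$. Here $v_\epsilon$ is a mollification of $v$, and $\zeta$ is smooth, negative on $K$, and of the required sign on $\p B$; an arbitrarily small constant is added to make $0$ a regular value. We let $\epsilon\to0$ and then $\tau\searrow0$. The measure of $K\cap\{w>0\}\cap\{v\le0\}$ tends to zero. Outside $K$ we have $v=u$, and in the first case we take $\zeta\equiv-1$. Hence
$$J_0[u]\le J_0[\max\{u,v\}]\qquad\text{and}\qquad J_0[u]\le J_0[\min\{u,v\}].$$
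The right hand sides add up to $J_0[u]+J_0[v]$, so $J_0[u]\le J_0[v]$. Enlarging $B$ slightly removes the restriction on the support.
\end{proof}

For a local minimizer $u$ of $J_0$, let $\Sigma(u)$ be the set of points of $\p\{u>0\}$ at which no blow-up is a rotation of some $P_\beta$. The following is known, and we recall how it is assembled.

\begin{prop}\label{prop:known}
The set $\Sigma(u)$ is closed. It is empty if $n\le6$, and $\H^s(\Sigma(u))=0$ if $n\ge7$ and $s>n-7$.
\end{prop}

\begin{proof}
For $u\ge0$ this is~\cite[Corollary~1.2]{OA}. In general, flat free boundaries of minimizers of $J_0$ are $C^{1,\gamma}$ by~\cite{C,DFS}. Hence $\Sigma(u)$ is closed, and limits of singular points along a blow-up sequence are singular.

If the Alt--Caffarelli--Friedman functional has a positive limit at a free boundary point, the blow-ups there are two-plane solutions, by the case of equality in the monotonicity formula (see~\cite{ACF} and~\cite[Chapter~2]{PSU}). If the limit is zero, the blow-ups are nonnegative, since $u^+$ is nondegenerate. So every blow-up at a point of $\Sigma(u)$ is a nonnegative minimizer that is singular at the origin. This is impossible for $n\le6$. If $\H^s(\Sigma(u))>0$, Federer's argument (see~\cite[Chapter~11]{G}) gives such a blow-up whose singular set has positive $\H^s$ measure, and therefore $s\le n-7$.
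\end{proof}

\section{Regularity of flat free boundaries}\label{sec:flat}

In this section $k\ge2$ and $L$ are fixed, and constants depend only on $n$, $k$ and $L$.

\subsection{Exact solutions}
Consider pairs $p=(f,b)$ of polynomials on $\R^{n-1}$, with $\deg f\le k$ and $\deg b\le k-1$. Let $|p|$ be the sum of the absolute values of their coefficients, and let $p_\beta:=(0,\beta)$. Suppose that $\sigma\in[0,1]$, $\beta\in[0,L]$ and $|p-p_\beta|$ is small. Put
\begin{equation}\label{DEFA}
a:=\big(1+b^2+\sigma H_{x_n-f}\big)^{1/2}.
\end{equation}
Let $U^+$ and $U^-$ be the harmonic functions that vanish on the graph of $f$ and have upward normal derivatives $a$ and $b$ there, respectively.

By the Cauchy--Kovalevskaya theorem with parameters, $U^\pm$ exist in a fixed neighborhood of the origin and are analytic in $(x,p,\sigma)$. By a dilation, this neighborhood contains $B_2$ when $|p-p_\beta|$ is small enough. For $p=p_\beta$ we have
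$$U^+=\alpha x_n,\qquad U^-=\beta x_n,\qquad\text{where }\alpha:=\sqrt{1+\beta^2}.$$
At $(p_\beta,0)$, the derivatives of $U^\pm$ in the direction $(\dot f,\dot b)$ are the harmonic polynomials $\dot U^\pm$ of degree at most $k$ such that
\begin{equation}\label{DER}
\dot U^+=-\alpha\dot f,\qquad\dot U^-=-\beta\dot f,\qquad\alpha\,\p_n\dot U^+=\beta\dot b,\qquad\p_n\dot U^-=\dot b\qquad\text{on }\{x_n=0\}.
\end{equation}

We say that a minimizer with tension $\sigma$ is {\em $\e$-close to $p$ in $B_r$} if, in $B_r$,
$$\{x_n>f+\e\}\subset\Om^+,\qquad\{x_n<f-\e\}\subset\Om^-,\qquad|u-U^\pm|\le\e\ \text{ on }\Om^\pm\cup\Gamma.$$
Under~\eqref{SCALE} with $x_0=0$, this becomes $(\e/r)$-closeness in $B_1$ to $(f(r\,\cdot)/r,\,b(r\,\cdot))$.

\subsection{Improvement of flatness}
It is essential in the next lemma that no relation is imposed between $\sigma$ and $\e$.

\begin{lem}\label{lem:improve}
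There exist $\eta\in(0,\frac14)$, $\delta_0\in(0,\eta)$ and $C_0>0$ with the following property. Let $(u,E)$ be a minimizer in $B_1$ that is $\e$-close to $p$ in $B_1$, where
$$\sigma\le\delta_0,\qquad0<\e\le\delta_0,\qquad|p-p_\beta|\le\delta_0,\qquad\beta\in[0,L].$$
Then it is $\e\eta^{k+1/2}$-close in $B_\eta$ to some $p'$ with $|p'-p|\le C_0\e$.
\end{lem}

\begin{proof}
The constants $\eta$ and $C_0$ are chosen in Step~3. If no $\delta_0$ works, there are counterexamples $(u_j,E_j)$ with $\sigma_j\to0$, $\e_j\to0$ and $p_j=(f_j,b_j)\to p_\beta$. Let $a_j$ and $U_j^\pm$ be as above, and set
$$v_j^\pm:=\frac{u_j-U_j^\pm}{\e_j}\quad\text{on }\Om_j^\pm\cup\Gamma_j,\qquad t_j(x):=\frac{x_n-f_j(x')}{\e_j}.$$
Then $|v_j^\pm|\le1$, and $|t_j|\le1$ on $\Gamma_j$. Along a subsequence, $v_j^\pm$ converge locally uniformly in $B_1\cap\{\pm x_n>0\}$ to harmonic functions $v^\pm$.

\smallskip
{\em Step 1: the linearized problem.} Let $R:=3/4$. Let $w_e$ and $w_o$ be the bounded harmonic functions in $B_R$, respectively even and odd in $x_n$, whose values on the open upper hemisphere are
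$$w_e(x)=\alpha v^+(x)+\beta v^-(\bar x),\qquad w_o(x)=\beta v^+(x)-\alpha v^-(\bar x).$$
Define
$$V^+:=\frac{\alpha w_e+\beta w_o}{\alpha^2+\beta^2},\qquad V^-:=\frac{\beta w_e+\alpha w_o}{\alpha^2+\beta^2},\qquad g:=-\frac{w_e}{\alpha^2+\beta^2}.$$
These functions are harmonic and bounded by $C$ in $B_R$. We have $V^\pm=v^\pm$ on $\p B_R\cap\{\pm x_n>0\}$, and
\begin{equation}\label{TRANS}
V^+=-\alpha g,\qquad V^-=-\beta g,\qquad\alpha\,\p_nV^+=\beta\,\p_nV^-\qquad\text{on }\{x_n=0\}.
\end{equation}
Let also $Z$ be the Poisson integral of $|x_n|^{-1/2}$ in $B_R$. It is positive, harmonic and even in $x_n$, and it tends to $+\infty$ at the equator of $\p B_R$.

\smallskip
{\em Step 2: convergence of the free boundaries.} We claim that
\begin{equation}\label{CONV}
\sup_{\Gamma_j\cap B_{R_0}}|t_j-g|\to0\qquad\text{for every }R_0<R.
\end{equation}
Suppose that, along a subsequence, $t_j-g\ge2\mu>0$ somewhere on $\Gamma_j\cap B_{R_0}$. Fix $\kappa>0$ such that $\kappa Z\le\mu$ in $B_{R_0}$. The differences $v^\pm-V^\pm$ are bounded and tend to zero at $\p B_R$ away from the equator, while $Z$ blows up at the equator. Hence we can fix $R_1\in(R_0,R)$ so close to $R$ that
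\begin{equation}\label{EDGE}
\begin{aligned}
\kappa Z&\ge1+\sup|g|&&\text{on }\p B_{R_1}\cap\{x_n=0\},\\
v^+-V^++\alpha(\kappa Z+\mu)&\ge\mu/2&&\text{on }\p B_{R_1}\cap\{x_n>0\},\\
v^--V^-+\beta(\kappa Z+\mu)&\ge0&&\text{on }\p B_{R_1}\cap\{x_n<0\},\quad\text{if }\beta>0.
\end{aligned}
\end{equation}
Let $m_j\ge\mu$ be the maximum of $t_j-g-\kappa Z$ on $\Gamma_j\cap\overline{B_{R_1}}$, attained at $y_j$. We may assume that $m_j\to m$ and $y_j\to y$. Then $y\in\{x_n=0\}$, and $|y|<R_1$ by the first line of~\eqref{EDGE}. Put $\zeta:=\kappa Z+m$.

Near $\overline{B_{R_1}}$, the set
$$S_j:=\{t_j=g+\kappa Z+m_j\}$$
is a smooth graph through $y_j$, which differs from that of $f_j$ by $O(\e_j)$ in every $C^l$ norm. Let $D_j^+$ and $D_j^-$ be the parts of $B_{R_1}$ above and below $S_j$. The set $D_j^+$ is connected, misses $\Gamma_j$ and meets $\Om_j^+$. So $D_j^+\subset\Om_j^+$, and $u_j\ge0$ on $S_j\cap B_{R_1}$.

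Let $\Psi_j^\pm$ be the bounded harmonic functions in $D_j^\pm$ that vanish on $S_j$ and equal $\pm u_j^\pm$ on the spherical part of the boundary. Since $u_j$ is harmonic in $D_j^+$ and $-u_j^-$ is superharmonic, we have $u_j\ge\Psi_j^\pm$ in $D_j^\pm$. Let $A_j^\pm\ge0$ be the upward normal derivatives of $\Psi_j^\pm$ at $y_j$. We apply Lemma~\ref{lem:visc}(a), with slopes tending to $A_j^+$ and $A_j^-$, to a defining function of $S_j$. By~\eqref{DEFA},
\begin{equation}\label{TEST}
(A_j^+)^2-(A_j^-)^2\le a_j(y_j')^2-b_j(y_j')^2+O(\sigma_j\e_j).
\end{equation}

We now expand $A_j^\pm$. The functions $(\Psi_j^\pm-U_j^\pm)/\e_j$ are harmonic and uniformly bounded. Their values on $S_j$ converge smoothly to $-\alpha(g+\zeta)$ and $-\beta(g+\zeta)$, respectively. Their values on the open hemispheres converge locally uniformly to $v^\pm$. Let $W^\pm$ be the bounded harmonic functions in the two halves of $B_{R_1}$ with these limit data. By the boundary Schauder estimates, the convergence to $W^\pm$ holds in $C^1$ up to the boundary near $y$. Since $D^2U_j^\pm\to0$, it follows that
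$$A_j^+=a_j(y_j')+\e_j\,\p_nW^+(y)+o(\e_j),\qquad A_j^-=b_j(y_j')+\e_j\,\p_nW^-(y)+o(\e_j).$$
Inserting this into~\eqref{TEST}, dividing by $\e_j$ and using $\sigma_j\to0$, we get
\begin{equation}\label{ONE}
\alpha\,\p_nW^+(y)\le\beta\,\p_nW^-(y).
\end{equation}

On the other hand, by~\eqref{TRANS} and~\eqref{EDGE}, the function $W^+-V^++\alpha\zeta$ vanishes on $\{x_n=0\}$ and is positive on the upper hemisphere. Since $\p_n\zeta(y)=0$, the Hopf lemma gives $\p_nW^+(y)>\p_nV^+(y)$. If $\beta>0$, then $W^--V^-+\beta\zeta$ is nonnegative in the lower half-ball and vanishes on $\{x_n=0\}$, so $\p_nW^-(y)\le\p_nV^-(y)$. Thus, whether or not $\beta=0$,
$$\alpha\,\p_nW^+(y)>\alpha\,\p_nV^+(y)=\beta\,\p_nV^-(y)\ge\beta\,\p_nW^-(y),$$
in contradiction with~\eqref{ONE}.

For the lower bound in~\eqref{CONV}, let $m_j$ be the maximum of $g-t_j-\kappa Z$ on $\Gamma_j\cap\overline{B_{R_1}}$ and take $S_j:=\{t_j=g-\kappa Z-m_j\}$. Then $D_j^-\subset\Om_j^-$. The functions $\Psi_j^\pm$, defined as before, now satisfy $u_j\le\Psi_j^\pm$, because $u_j^+$ is subharmonic. The argument applies with Lemma~\ref{lem:visc}(b) and with the inequalities reversed. This proves~\eqref{CONV}.

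\smallskip
{\em Step 3: conclusion.} On $\Gamma_j$ we have $u_j=0$, so that $v_j^+=-\alpha t_j+o(1)$ and $v_j^-=-\beta t_j+o(1)$. By~\eqref{TRANS} and~\eqref{CONV}, $v_j^\pm-V^\pm\to0$ uniformly on $\Gamma_j\cap B_{R_0}$, for every $R_0<R$. Given $\kappa>0$, if $R_0$ is close to $R$, then
$$|v_j^\pm-V^\pm|\le\kappa(Z+1)+o(1)\qquad\text{on }\p(\Om_j^\pm\cap B_{R_0}).$$
By the maximum principle this holds inside as well. As $\kappa$ is arbitrary, $v_j^\pm-V^\pm\to0$ uniformly on $(\Om_j^\pm\cup\Gamma_j)\cap B_{1/2}$.

Let $\dot f$ and $\dot b$ be the Taylor polynomials at $0$ of $g(\cdot,0)$ and $\p_nV^-(\cdot,0)$, of degrees $k$ and $k-1$. Then $|(\dot f,\dot b)|\le C_0$ by interior estimates. By~\eqref{DER} and~\eqref{TRANS}, $\dot U^\pm$ are the Taylor polynomials of degree $k$ of $V^\pm$. The exact solutions associated with $p_j':=p_j+\e_j(\dot f,\dot b)$ are $U_j^\pm+\e_j\dot U^\pm+o(\e_j)$. Therefore $(u_j,E_j)$ is $\e_j(C\eta^{k+1}+o(1))$-close to $p_j'$ in $B_\eta$, with $C$ independent of the sequence. Choosing $\eta$ with $C\eta^{1/2}\le1/2$, we reach a contradiction.
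\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
We iterate Lemma~\ref{lem:improve} down to the scale $\sigma$, and then use Lemma~\ref{lem:fixed}.

Let $\e>0$ be small. We have $u>0$ where $x_n>\e_0$. By Lemma~\ref{lem:nondeg}, the points of $B_{7/8}$ with $x_n<-\e_0/\delta$ belong to $\Om^-$. Fix $z\in\Gamma\cap B_{3/4}$ and rescale $B_{1/16}(z)$ to $B_1$, keeping the notation. If $\e_0$ is small in terms of $\e$, we obtain a minimizer in $B_2$ with $0\in\Gamma$ and $\sigma\le\delta_0$, which is $\e$-close to $p_\beta$ in $B_1$. By Theorem~\ref{thm:lip}, $|\na u|\le C$.

Set $\e_i:=\e\eta^{i(k-1/2)}$. As long as $\sigma\eta^{-i}\le\delta_0$, we apply Lemma~\ref{lem:improve}, with $\e_i$, to the minimizer rescaled by $\eta^i$. To see that this is legitimate, note that rescaling increases no coefficient of $p-p_\beta$ except $f(0)$, and that $|f(0)|\le\e_i$ since $0\in\Gamma$. So $|p-p_\beta|\le C\e\le\delta_0$ at every step.

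The process stops at a radius $r=\eta^i$ with $\delta_0<\sigma/r\le1$. In the variables before the iteration, we have found a polynomial $F$ of degree at most $k$ such that
\begin{equation}\label{POLY}
\Gamma\cap B_r\subset\{|x_n-F(x')|\le\e r^{k+1/2}\},
\end{equation}
with $\Om^+$ above and $\Om^-$ below this strip. Its coefficients of degree $l\le k$ are bounded by $\sum_iC_0\e_i\eta^{-i(l-1)}\le C\e$.

If $\e$ is small in terms of $\delta_0$, Lemma~\ref{lem:fixed} applies at scale $r$, with $\sigma_*=\delta_0$. Thus $\Gamma$ is, near $0$, the graph of a function $f$ with $\Om^+$ above it, and
$$h(x'):=\frac{(f-F)(rx')}r\qquad\text{satisfies}\qquad\|h\|_{C^m(B_{1/2}')}\le C_m\quad\text{for every }m.$$
By~\eqref{POLY}, $|h|\le\e r^{k-1/2}$. Interpolating, with $m=2k^2$,
$$\|h\|_{C^k(B_{1/2}')}\le C\big(\e r^{k-1/2}\big)^{1-k/m}\le C\e^{1/2}r^{k-1}.$$
Hence $|D^lf(0)|\le C\e+C\e^{1/2}r^{k-l}\le C\e^{1/2}$ for $1\le l\le k$.

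So, near each of its points in $B_{3/4}$, the original free boundary is a smooth graph with $\Om^+$ above and $\Om^-$ below, and its derivatives up to order $k$ at that point are at most $C\e^{1/2}$. As all crossings have the same orientation, each vertical segment $\{x'\}\times(-\frac12,\frac12)$ with $x'\in B_{1/2}'$ meets $\Gamma$ exactly once. The theorem follows by taking $\e$ small.
\end{proof}

\section{Partial and full regularity of the free boundary}\label{sec:partial}

Let $\mathcal M_L$ be the class of minimizers in $B_2$, with any $\sigma>0$, such that $0\in\Gamma$ and $|\na u|\le L$. We use a covering argument that is customary for minimal surfaces.

\begin{lem}\label{lem:cover}
Let $s>\max\{n-7,0\}$. There exists $c=c(n,k,L,s)>0$ such that, for any element of $\mathcal M_L$, the set $\{x\in\Gamma\cap\overline{B_1}:\rho_k(x)\le c\}$ is covered by balls $B_{r_i}(x_i)$ with
$$x_i\in\Gamma\cap\overline{B_1},\qquad c\le r_i\le\frac14,\qquad\sum_ir_i^s\le\frac12.$$
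This set is empty if $n\le6$, and also if $n=7$ and $\sigma\ge1$.
\end{lem}

\begin{proof}
Otherwise, take counterexamples $(u_j,E_j)$ for $c=1/j$. Along a subsequence, $u_j\to u$ uniformly and one of the following two cases occurs.

If $\sigma_j\to0$, then $u$ minimizes $J_0$ by Proposition~\ref{prop:limit}, and we set $\Sigma:=\Sigma(u)$. Near a point outside $\p\{u>0\}$, the sets $\Gamma_j$ are eventually absent. At a point of $\p\{u>0\}\setminus\Sigma$, some rescaling of $u$ is within $\e_0/2$ of a rotation of $P_\beta$, with $\beta\le L$. Theorem~\ref{thm:flat} then applies to $(u_j,E_j)$ at that fixed scale, for large $j$.

If $\inf\sigma_j>0$, then by Lemma~\ref{lem:fixed} and (T1) we may assume that $E_j$ converges to a $\Lambda$-minimal set, and we let $\Sigma$ be its singular set. At any other point of its boundary, the second part of Lemma~\ref{lem:fixed} applies to $(u_j,E_j)$ at a fixed small scale, for large $j$.

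In both cases, each point of $\overline{B_1}\setminus\Sigma$ has a neighborhood in which $\rho_k$ is bounded from below on $\Gamma_j$, uniformly for large $j$. By Proposition~\ref{prop:known} and (T2), the compact set $\Sigma\cap\overline{B_1}$ is $\H^s$-null, and it is empty under the assumptions in the last sentence of the lemma. Cover it by finitely many open balls of radii $r_i/2\le1/8$, with $\sum r_i^s\le1/2$. By compactness, outside these balls $\rho_k$ is bounded from below on $\Gamma_j\cap\overline{B_1}$, for large $j$. We discard the balls that miss $\Gamma_j\cap\overline{B_1}$ and recenter the others on this set, doubling their radii. This contradicts the choice of $(u_j,E_j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:lip}, the rescalings~\eqref{SCALE} with $x_0\in\Gamma\cap B_{1/2}$ and radius at most $1/8$ belong to $\mathcal M_L$, with $L=L(n,M)$. So (i) follows from Lemma~\ref{lem:cover} with the radius $1/8$, and (ii) with the radius $\min\{\sigma,1/8\}$.

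To prove (iii), let $s:=n-q$. It suffices to cover $X:=\{x\in\Gamma\cap\overline{B_1}:\rho_k(x)\le r\}$ for an element of $\mathcal M_L$ and for $r\le c$. Start from $\overline{B_1}$. Whenever a ball of the current covering has radius $R\ge r/c$, rescale it to unit size and replace it by the balls given by Lemma~\ref{lem:cover}. The new family still covers $X$, the doubled balls stay in $B_2$, and the sum of the $s$-th powers of the radii does not increase. After finitely many steps all the radii lie in $[r,r/c)$. There are then at most $r^{-s}$ balls, and each is covered by $C$ balls of radius $r$.
\end{proof}

\section{Failure of uniform estimates from dimension seven}\label{sec:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By~\cite{DJ}, there is a nonnegative minimizer of $J_0$ in $\R^7$, homogeneous of degree one, whose free boundary is smooth away from the origin and is not a hyperplane. Extended constantly in the other variables, it gives a minimizer $U$ in $\R^n$ that is singular along $\Pi:=\{0\}\times\R^{n-7}$. Passing to positive parts, we see that $U$ also minimizes among functions of any sign.

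Let $(u_\s,E_\s)$, with $\s$ standing for $\sigma$, be defined as follows: it minimizes~\eqref{EN} in $B_2$ among the pairs equal to $(U,\{U>0\})$ outside $B_1$. Then $J_0[u_\sigma]\le J_0[U]+C\sigma$ in $B_2$. By lower semicontinuity, any weak limit $u$ as $\sigma\to0$ minimizes $J_0$ in $B_2$ and equals $U$ outside $B_1$.

The function $u$ is continuous, and harmonic where it is positive. Every component of the cone $\{U>0\}$ reaches outside $B_1$, so unique continuation gives $u=U$ on $\{U>0\}$. The energies being equal, $\na u=0$ a.e.\ elsewhere, and thus $u=U$. By Theorem~\ref{thm:lip} and Proposition~\ref{prop:limit}, $u_\sigma\to U$ locally uniformly in $B_1$, and $\Gamma_\sigma\to\p\{U>0\}$ locally in the Hausdorff sense.

Let $z\in\Pi\cap\overline{B_{1/4}}$, and let $x_\sigma\in\Gamma_\sigma$ converge to $z$. Then $\rho_k(x_\sigma)\to0$. Indeed, otherwise the cone $\p\{U>0\}$ would be a $C^{1,1}$ graph near its vertex $z$, hence a hyperplane. This rules out (i).

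For fixed $r<1/8$ and small $\sigma$, it also follows that the $r$-neighborhood of $\{x\in\Gamma_\sigma\cap B_{1/2}:\rho_k(x)\le r\}$ contains the $(r/2)$-neighborhood of $\Pi\cap B_{1/4}$. The latter has volume at least $cr^7$, which rules out (iii) for $q>7$.
\end{proof}

\end{document}
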